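\documentclass[11pt]{article}
\usepackage[textwidth=480pt,textheight=650pt,centering]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\G}{\mathsf G}
\newcommand{\M}{\mathsf M}
\newcommand{\D}{\mathsf D}
\newcommand{\Dcal}{\mathcal D}
\newcommand{\Ecal}{\mathcal E}
\newcommand{\Tcal}{\mathcal T}
\newcommand{\Ccal}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}

\title{The dense weakly self-avoiding walk on a torus\\ is diffusive in dimensions three and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the weakly self-avoiding walk on a discrete torus of side $r$ is diffusive at every supercritical fugacity, for every strength $\beta\in(0,1)$ of the repulsion and in every dimension $d\ge3$. The walk then has positive density, and its subwalks of $t$ steps have mean displacement of order $\sqrt t$ for all $t$ up to order $r^2$. This is the exponent $1/2$ predicted by Flory for dense polymers. We also prove that if $\beta\to0$ arbitrarily slowly at fixed fugacity, then the finite-dimensional distributions of the rescaled walk, seen from a uniform time, converge to those of Brownian motion on the continuum torus. The proofs treat the walk as a random Eulerian circuit of its own trace.
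\end{abstract}

\section{Introduction and results}

\subsection{Introduction}

The weakly self-avoiding walk (WSAW) is a simple random walk which pays a factor $1-\beta$ for each self-intersection. On $\Z^d$ with $d>4$ and $\beta$ small, the repulsion only changes the diffusion constant \cite{BS85}. The same holds for the strictly self-avoiding walk \cite{HS92}; see \cite{DMPS} for a recent approach to high dimensions. For $d=3$ the walk is expected to swell, with $t$ steps covering a distance of about $t^{0.588}$. Flory \cite{Flory} predicted that the swelling disappears at positive density. A piece of a dense polymer gains nothing by avoiding itself, since it then meets other pieces, so it should look like a random walk. This \emph{ideality hypothesis} underlies the theory of polymer melts. See \cite{dG} for the theory, and \cite{Witt} for simulations and lower-order corrections.

The torus of volume $V=r^d$ is a natural place to study the passage from dilute to dense walks. For $d>4$ and small $\beta$, Michta and Slade \cite{MS} showed that the partition function of $n$-step walks has its $\Z^d$ asymptotics when $n\ll V^{1/2}$. Michta \cite{Mi} deduced that these walks scale to Brownian motion on the continuum torus, and asked what happens to longer walks, in particular in the dense phase. These works, like the plateau estimates of \cite{Liu}, compare the torus with the critical or subcritical model on $\Z^d$.

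Much less is known at positive density. There are precise results on the complete graph \cite{Slade} and on a hierarchical lattice \cite{GI}. On the Euclidean lattice, Duminil-Copin, Kozma and Yadin \cite{DKY} proved that the supercritical self-avoiding walk in a domain is space-filling, and observed that for $d\ge3$ it is unclear in what sense it could have a scaling limit. To our knowledge, no bound of diffusive order on the displacement has been proved at positive density.

We prove upper and lower bounds of this order for the WSAW. They hold throughout the supercritical phase and need no small parameter. They include $d=3$, where the dilute walk is not understood. For small $\beta$ we also show that the rescaled walk is close to Brownian motion.

\subsection{Notation}

Throughout, $d\ge3$, $r\ge3$, $\T=(\Z/r\Z)^d$ and $V=r^d$. A \emph{bond} is a pair of nearest neighbours $b=\{x,x+\mathbf e_i\}$, and $x$ is its \emph{base point}. Distances to a bond are measured from its base point. We write $\Lambda_s(x)=x+[-s,s]^d$ and $\langle x\rangle=1+\operatorname{dist}(0,x)$. The positive constants $c,C$ may change from line to line and never depend on $r$. The relation $f\ll g$ means $f/g\to0$.

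\subsection{The weakly self-avoiding walk}

Let $\omega=(\omega(0),\dots,\omega(n))$ be a nearest-neighbour walk. We set $N=n+1$ and let $L_x$ be the number of visits of $\omega$ to $x$. For $\beta\in(0,1)$ and a fugacity $z>0$, the \emph{weight} of $\omega$ is
\begin{equation}\label{e:weight}
 z^n\prod_x(1-\beta)^{\binom{L_x}2}.
\end{equation}
Let $c_nz^n$ be the total weight of the $n$-step walks from the origin in $\Z^d$. By submultiplicativity the limit $1/z_c(\beta)=\lim c_n^{1/n}$ exists, $c_n\ge z_c^{-n}$, and $z_c\ge 1/(2d)$. An $n$-step simple random walk has at most $Cn$ self-intersections on average. Jensen's inequality therefore gives $z_c(\beta)\to1/(2d)$ as $\beta\to0$.

On $\T$ the total weight of all walks, of all lengths and with all starting points, is finite for every $z$. We let $\P=\P_{\beta,z,r}$ be the corresponding probability measure and $\E$ its expectation. Given $n$, this is the torus WSAW of \cite{Mi}, translated by a uniform vector. The \emph{supercritical phase} is $z>z_c(\beta)$.

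Let $\hat\omega$ be the lift of $\omega$, that is, the walk in $\Z^d$ which starts at $0$ and has the same steps. We measure the size of subwalks by
\[
 \Dcal_t=\frac1N\sum_{s=0}^{n-t}|\hat\omega(s+t)-\hat\omega(s)|,
\]
which is zero if $t>n$.

\subsection{Main results}

\begin{theorem}\label{thm:main}
Let $d\ge3$, $\beta\in(0,1)$ and $z>z_c(\beta)$. There are $c,C>0$, depending only on $d,\beta,z$, such that for all $r$
\begin{equation}\label{e:main}
 c\sqrt t\le\E\,\Dcal_t\le C\sqrt t\qquad(1\le t\le cr^2).
\end{equation}
The upper bound holds for all $t\ge1$. The lower bound remains true if displacements are measured by the torus distance. Moreover $cV\le\E N\le CV$ and $\E|\hat\omega(n)|^2\le C\,\E N$.
\end{theorem}

Let $U$ be uniform on $\{0,\dots,n\}$. Reading times modulo $N$, let $Y_j\in[-r/2,r/2)^d$ be the representative of $\omega(U+j)-\omega(U)$. Theorem~\ref{thm:main} shows that the rescaling of \cite{Mi}, with time divided by $r^2$ and space by $r$, remains the correct one at positive density. Our second result identifies the limit when the repulsion is weak. Let $B$ be Brownian motion on $\R^d$ with $E|B_1|^2=1$.

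\begin{theorem}\label{thm:BM}
Let $d\ge3$ and fix $z>1/(2d)$. Let $r\to\infty$ and $\beta\to0$, with no relation between the two. Then, in the sense of finite-dimensional distributions,
\[
 \big(r^{-1}Y_{\lfloor sr^2\rfloor}\bmod1\big)_{s\ge0}\Rightarrow(B_s\bmod1)_{s\ge0}.
\]
If $1\ll t\ll r^2$, then $(t^{-1/2}Y_{\lfloor st\rfloor})_{s\ge0}\Rightarrow B$ in the same sense.
\end{theorem}

In Theorem~\ref{thm:BM} the density $N/V$ is of order $1/\beta$, so the interaction energy per step does not vanish. Since $\beta$ may decrease arbitrarily slowly, it follows that for fixed small $\beta$ every subsequential limit as $r\to\infty$ has finite-dimensional distributions close to those of Brownian motion.

\subsection{Discussion}

We expect the limit to be exactly Brownian for every fixed $\beta$ and $z>z_c$, with a diffusion constant depending on both. We do not prove this. Nor do we prove tightness in the uniform topology, or estimates for the particular subwalk that starts at time $0$. The strictly self-avoiding walk is not covered, and neither are the lengths $V^{1/2}\ll n\ll V$.

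The weight \eqref{e:weight} depends only on how often each bond is traversed. Given these numbers, the walk is a uniform Eulerian circuit of an inhomogeneous multigraph, as in the theory of partial exchangeability \cite{DF}. The proof then has three parts.

First we fix the orientations of the edges and bound sums along pieces of the circuit (Section~\ref{sec:euler}). The tools are the BEST theorem, the rotor-router description of circuits \cite{HLMPPW}, and the potential function of Holroyd and Propp \cite{HP}. The resulting inequality resembles that of Kipnis and Varadhan \cite{KV}, and we use it through a forward--backward decomposition modelled on \cite{LZ}.

Second, the random orientation creates a divergence-free drift. Such a drift can make a walk superdiffusive unless it satisfies an $H_{-1}$ bound, as in \cite{KT}. We prove this bound by reversing excursions, which gives a self-improving inequality for the fluctuations of the current (Section~\ref{sec:torus}). This is the central step. The inequality closes because the gradient of the Green function is square summable for $d\ge3$.

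Third, we show that the trace of a supercritical walk is locally well connected (Section~\ref{sec:trace}). We fill holes following the idea of \cite{DKY}, and merge components by adapting the sprinkling argument of Benjamini and Tassion \cite{BT}.

\section{The dense walk as an Eulerian circuit}

\subsection{Set-up}

We add to $\omega$ a \emph{closing edge} from $\omega(n)$ to $\omega(0)$, which is not counted as a step. Let $k_{xy}$ be the number of steps from $x$ to $y$, and set
\[
 m_{xy}=k_{xy}+k_{yx},\qquad J_{xy}=k_{xy}-k_{yx}.
\]
Let $\M$ be the undirected multigraph on the visited vertices with $m_b$ labelled copies of each bond $b$, together with the distinguished closing edge. We assign the labels to the steps uniformly at random. Then $\omega$ is an Eulerian circuit of $\M$ of length $N$. It orients the edges, and we call the resulting directed multigraph $\G$. The visits to a vertex $x$ cut the circuit into $L_x$ \emph{excursions}.

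A \emph{flow} is a function $a$ on oriented bonds with $a_{xy}=-a_{yx}$. We regard it also as a function on the edges of $\G$ which vanishes on the closing edge. For any function $\zeta$ on edges, $\zeta(\gamma)$ is its sum along a trail $\gamma$. The step vector $X_{xy}=y-x$ is an $\R^d$-valued flow, and $X(\omega)=\hat\omega(n)$.

\begin{lemma}[Reversing excursions]\label{lem:flip}
Given $\M$, the circuit is uniform among the Eulerian circuits of $\M$. Given $\G$, it is uniform among those of $\G$. The law given $\M$ is invariant under permuting and reversing the excursions from any fixed vertex. If a flow $a$ is supported on the bonds containing $x$, then
\begin{equation}\label{e:local}
 \E[a(\omega)^2\mid\M]\le2\sum_ym_{xy}a_{xy}^2 .
\end{equation}
In particular $\E[J_b^2\mid\M]\le2m_b$.
\end{lemma}

\begin{proof}
The weight and the number of labellings depend only on $\M$, which proves the first three assertions. Reversing each excursion $\gamma$ from $x$ with probability $1/2$ shows that $a(\omega)^2$ and $\sum_\gamma a(\gamma)^2$ have the same conditional mean. Each excursion has at most two edges at $x$, and \eqref{e:local} follows.
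\end{proof}

The \emph{trace} is the connected graph formed by the visited vertices and the bonds with $m_b\ge1$. Let $\pi(x)$ be a visited vertex nearest to $x$ in graph distance. For a bond $b=\{x,y\}$ with base point $x$, let $h_b\ge1$ be the least integer such that $\pi(x)$ and $\pi(y)$ are joined by a path of the trace inside $\Lambda_{h_b}(x)$.

Given a parameter $\rho\ge1$, call $b$ \emph{thin} if $m_b<\rho$. With an exponent $q_0=q_0(d)\ge1$ to be chosen in Section~\ref{sec:torus}, set
\begin{equation}\label{e:K}
 K=K_\rho=2+\frac1V\sum_b\Big(\frac{m_b}\rho+\rho h_b1_{\{b\text{ thin}\}}\Big)^{q_0},
 \qquad \eta=\frac1N\sum_b\Big|m_b-\frac N{dV}\Big|.
\end{equation}
Both are functions of $\M$.

\subsection{Reduction of proof}

The first two propositions concern a fixed multigraph and do not involve $\beta$ or $z$.

\begin{prop}\label{prop:diff}
There is $C=C(d)$ such that, for every $\M$, every $\rho\ge1$ and every $t\ge1$,
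\[
 K^{-C}\le\frac N{\rho V}\le K^C,\qquad
 \E[|\hat\omega(n)|^2\mid\M]\le K^CN,\qquad \E[\Dcal_t\mid\M]\le K^C\sqrt t .
\]
If $\rho=1$ and $t\le K^{-C}r^2$, then $\E[\Dcal_t\mid\M]\ge K^{-C}\sqrt t$, also for the torus distance.
\end{prop}

\begin{prop}\label{prop:BM}
Consider a sequence of multigraphs $\M$ and parameters $\rho$ with $r\to\infty$, $\rho\to\infty$, $K_\rho$ bounded and $\eta\to0$. Then the conclusions of Theorem~\ref{thm:BM} hold under $\P(\,\cdot\mid\M)$.
\end{prop}

The third proposition verifies their hypotheses for the WSAW.

\begin{prop}\label{prop:trace}
{\rm(i)} If $z>z_c(\beta)$, then $\sup_r\E K_1^q<\infty$ for every $q$.

{\rm(ii)} If $z>1/(2d)$, there is $\delta>0$ such that, as $r\to\infty$ and $\beta\to0$, the mean $\E K_{\delta/\beta}$ stays bounded and $\eta\to0$ in probability.
\end{prop}

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:BM}}

For Theorem~\ref{thm:main}, take $\rho=1$ and average Proposition~\ref{prop:diff} over $\M$, using Proposition~\ref{prop:trace}(i). For the lower bounds, restrict to an event $\{K\le K_0\}$ of probability at least $1/2$.

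For Theorem~\ref{thm:BM}, take $\rho=\delta/\beta$ and choose $\eta_0\to0$ so slowly that $\P(\eta>\eta_0)\to0$. Proposition~\ref{prop:BM} applies to every admissible sequence. Hence the conditional finite-dimensional distributions converge uniformly on $\{K\le K_0,\ \eta\le\eta_0\}$, for each $K_0$. Letting $K_0\to\infty$ completes the proof.\qed

\section{Sums along a random Eulerian circuit}\label{sec:euler}

\subsection{Set-up}

In this section $\G$ is any finite connected directed multigraph in which each vertex $x$ has in-degree and out-degree $L_x$. Loops are allowed. The expectation $E$ is over a uniform Eulerian circuit of $\G$, and constants are absolute. An edge $e$ goes from $e^-$ to $e^+$. Set
\[
 \Delta f(x)=\sum_{e^-=x}\big(f(x)-f(e^+)\big),\qquad
 \Ecal(f)=(f,\Delta f)=\tfrac12\sum_e\big(f(e^+)-f(e^-)\big)^2,
\]
and let $R(x,y)=\sup_f(f(x)-f(y))^2/\Ecal(f)$ be the effective resistance.

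We use two classical facts \cite[Section 5.6]{St}. Let $\Delta^A$ be $\Delta$ with the rows and columns in $A$ deleted. By the matrix-tree theorem, $\det\Delta^A$ counts the spanning forests oriented towards $A$, and the same holds with edge weights. By the BEST theorem, $\tau(\G)=\det\Delta^{\{o\}}$ does not depend on $o$, and the number of circuits is
\begin{equation}\label{e:BEST}
 \tau(\G)\prod_x(L_x-1)!.
\end{equation}
More precisely, fix the order in which the edges leaving $o$ are used. The circuits then correspond bijectively to the choices of a spanning tree $F$ oriented towards $o$ and, at each $x\ne o$, of an order of the outgoing edges in which the tree edge $F_x$ is last.

If $o\in A$, $x\notin A$ and $f=(\Delta^A)^{-1}1_{\{x\}}$ is extended by zero, then $f(x)^2\le R(x,o)\Ecal(f)=R(x,o)f(x)$. Cramer's rule gives
\begin{equation}\label{e:det}
 \det\Delta^{A\cup\{x\}}\le R(x,o)\det\Delta^A .
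\end{equation}

\subsection{Excursions}

A function $\xi$ on edges is \emph{centred} if $\sum_{e^-=x}\xi_e=0$ for every $x$.

\begin{lemma}[Sums along excursions]\label{lem:rotor}
Let $\gamma_1,\dots,\gamma_{L_o}$ be the excursions from $o$, indexed by their first edges. Let $\xi$ be real and centred, and set $\sigma^2=\sum_e(1+R(e^-,o))\xi_e^2$. Then
\begin{equation}\label{e:var}
 E\sum_i\xi(\gamma_i)^2\le C\sigma^2 .
\end{equation}
If also $|\xi|\le1$ and $\xi$ vanishes on the edges leaving $o$, then for all fixed $\phi_i\in[-1,1]$,
\begin{equation}\label{e:exp}
 E\exp\sum_i\phi_i\xi(\gamma_i)\le e^{C\sigma^2}.
\end{equation}
\end{lemma}

\begin{proof}
To deduce \eqref{e:var} from \eqref{e:exp}, separate the first edge of each excursion, apply \eqref{e:exp} to $\theta\xi$ with independent random signs $\phi_i$, and let $\theta\to0$. By convexity it suffices to prove \eqref{e:exp} for $\phi_i=\pm1$. Since $\sum_i\xi(\gamma_i)=0$, the exponent is then $2\sum_{i\in A}\xi(\gamma_i)$ for a fixed set $A$.

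The law of the family $(\gamma_i)$ does not depend on the order in which it is traversed, so we traverse $A$ first. In the BEST bijection, an order with last element $F_x$ is the same as a cyclic order. The circuit is thus given by a uniform tree $F$ and independent uniform cyclic orders. It is generated by placing a pointer on $F_x$ at each $x\ne o$, and at each visit advancing the pointer and following it.

Let $F'$ be the pointers after the excursions in $A$. At a vertex that has been visited, the pointer shows the last exit, and these pointers lead to $o$. At the other vertices it is unchanged. So $F'$ is a tree. Running the remaining excursions turns $F'$ back into $F$. For fixed cyclic orders, $F\mapsto F'$ is therefore a bijection of the trees, and $F'$ is again uniform and independent of the cyclic orders.

List the edges leaving $x$ in cyclic order as $e_{x,1},\dots,e_{x,L_x}=F_x$, and define
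\[
 \Psi(F)=\sum_{x\ne o}\sum_{j=1}^{L_x}\frac j{L_x}\,\xi(e_{x,j}).
\]
As $\xi$ is centred, advancing a pointer to $e$ adds $\xi_e$ to $\Psi$. Hence $\sum_{i\in A}\xi(\gamma_i)=\Psi(F')-\Psi(F)$. By the Cauchy--Schwarz inequality it remains to show that $Ee^{\theta(\Psi-E\Psi)}\le e^{C\sigma^2}$ for $\theta=\pm4$.

Given $F$, the mean of $\Psi$ is $\frac12\sum_x\xi(F_x)$. Generate the orders by independent uniform labels on the edges outside $F$. Changing the label of an edge $e$ leaving $x$ changes $\Psi$ by at most $|\xi_e|+L_x^{-1}\sum_{f^-=x}|\xi_f|$. The squares of these numbers sum to at most $4\sum\xi_e^2$. The bounded differences inequality thus gives the required bound for $\Psi-E[\Psi\mid F]$, conditionally on $F$.

For the conditional mean, put $\alpha_e=e^{\theta\xi_e/2}-1$. On functions vanishing at $o$, define $Q$ by
\[
 (f,Qg)=\sum_e\alpha_ef(e^-)\big(g(e^-)-g(e^+)\big),
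\]
and let $T=(\Delta^{\{o\}})^{-1}Q$. The matrix-tree theorem gives $E\exp(\frac\theta2\sum_x\xi(F_x))=\det(1+T)$, and also
\[
 \operatorname{tr}T=E\sum_x\alpha(F_x)\le\tfrac\theta2E\sum_x\xi(F_x)+C\sum_e\xi_e^2 .
\]
From $|1+w|\le\exp(\operatorname{Re}w+|w|^2/2)$ and Schur's inequality for eigenvalues,
$\det(1+T)\le\exp(\operatorname{tr}T+\frac12\|T\|_{\rm HS}^2)$. Here we take the Hilbert--Schmidt norm for the inner product $\Ecal$. Let $(f_i)$ be an $\Ecal$-orthonormal basis. Since $\Ecal(Tg)=(Tg,Qg)$, we have $\Ecal(Tg)\le\sum_i(f_i,Qg)^2$. The gradients of the $f_j$, divided by $\sqrt2$, are orthonormal on edges. By Bessel's inequality,
\[
 \|T\|_{\rm HS}^2\le\sum_{i,j}(f_i,Qf_j)^2\le2\sum_e\alpha_e^2\sum_if_i(e^-)^2=2\sum_e\alpha_e^2R(e^-,o)\le C\sigma^2.\qedhere
\]
\end{proof}

\begin{lemma}[Crossings]\label{lem:cross}
For $x\ne y$, the number $Z_{xy}$ of excursions from $x$ that visit $y$ satisfies $E[1/Z_{xy}]\le R(x,y)$.
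\end{lemma}

\begin{proof}
Match incoming to outgoing edges at every vertex other than $x,y$, in such a way that no closed trail avoids $\{x,y\}$. By \eqref{e:BEST} with $x$ and $y$ identified, there are $\det\Delta^{\{x,y\}}\prod_{u\ne x,y}(L_u-1)!$ such matchings. Each determines $Z_{xy}$. By \eqref{e:BEST} for a graph with two vertices, each extends to $Z_{xy}(L_x-1)!(L_y-1)!$ circuits. Thus $E[1/Z_{xy}]\le\det\Delta^{\{x,y\}}/\tau(\G)$, and \eqref{e:det} applies.
\end{proof}

\subsection{Cutting the circuit}

Suppose that numbers $R_x\ge0$ satisfy $R(x,y)\le R_x+R_y$. For a function $\zeta$ on edges define
\[
 R_e=R_{e^-}+R_{e^+},\qquad\|\zeta\|^2=\sum_e(1+R_e)|\zeta_e|^2,\qquad
 \dv\zeta(x)=\sum_{e^-=x}\zeta_e-\sum_{e^+=x}\zeta_e,
\]
and $(\D\zeta)_e=\dv\zeta(e^-)/L_{e^-}$. Let $\zeta^\to_e$ be $\zeta_e$ minus the average of $\zeta$ over the edges leaving $e^-$. Let $\zeta^\leftarrow_e$ be $\zeta_e$ minus its average over the edges entering $e^+$. Then $\zeta^\to$ is centred and $\sum_e(1+R_{e^-})|\zeta_e^\to|^2\le\|\zeta\|^2$. The same holds for $\zeta^\leftarrow$ in the reversed graph. For consecutive edges $e_0,\dots,e_j$, the definitions give
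\begin{equation}\label{e:LZ}
 \D\zeta(e_1,\dots,e_j)=\zeta^\leftarrow(e_0,\dots,e_{j-1})-\zeta^\to(e_1,\dots,e_j)+\zeta_{e_j}-\zeta_{e_0}.
\end{equation}
In particular $\D\zeta(\gamma)=\zeta^\leftarrow(\gamma)-\zeta^\to(\gamma)$ when $\gamma$ is closed.

Given a set $S$ of edges and $e\in S$, the \emph{chain} $\gamma_e$ is the part of the circuit after $e$, up to and including the next edge of $S$.

\begin{lemma}[Sums along chains]\label{lem:cut}
Let $H=1+\log(1+|S|)+\sum_{e\in S}R_e$. For every complex $\zeta$ and all fixed $|\phi_e|\le1$,
\begin{align}
 \Big|E\sum_{e\in S}\phi_e\zeta^\to(\gamma_e)\Big|&\le C\sqrt H\,\|\zeta\|,\label{e:cuta}\\
 E\sum_{e\in S}\big(|\zeta^\to(\gamma_e)|+|\D\zeta(\gamma_e)|\big)&\le C\sqrt{H+|S|}\,\|\zeta\|.\label{e:cutb}
\end{align}
\end{lemma}

\begin{proof}
We may take $\zeta$ and $\phi$ real. Let $o$ minimise $R_o$, let $e_0$ leave $o$, and put $S'=S\cup\{e_0\}$. Form $\G'$ by subdividing each edge of $S'$ and identifying all the new vertices to one vertex $\dagger$. Its energy is at least $\Ecal/2$, and $o$ is adjacent to $\dagger$. So the resistance from $x$ to $\dagger$ is at most $C(1+R_x)$.

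The excursions from $\dagger$ induce a permutation of $S'$. Conditioned on this permutation being cyclic, they have the law of the chains $\gamma'_e$ of $\G$ cut at $S'$. By \eqref{e:BEST} the conditioning has probability $\tau(\G)/\tau(\G')$. Sort the trees of $\G'$ by the nonempty set $I\subset S'$ of edges through which they enter $\dagger$. Apply \eqref{e:det} repeatedly to the tails of $I$, starting from a tail with least $R_x$, namely that of $e_0$ if $e_0\in I$. This gives
\[
 \tau(\G')/\tau(\G)\le|S'|\prod_{e\in S}(1+2R_e)\le e^{2H}.
\]

Fix $\theta>0$ and let $\xi=(\zeta1_{\{2\theta|\zeta|\le1\}})^\to$. Then $|\theta\xi|\le1$ and $\sum_e|\zeta_e^\to-\xi_e|\le4\theta\|\zeta\|^2$. On a subdivided edge, place $\xi_e$ on the first half. Then \eqref{e:exp} in $\G'$ and Jensen's inequality give, for every finite $\Phi\subset[-1,1]^{S'}$,
\[
 E\max_{\phi\in\Phi}\sum_{e\in S'}\phi_e\zeta^\to(\gamma_e')\le\frac{2H+\log|\Phi|}\theta+C\theta\|\zeta\|^2 .
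\]
We optimise over $\theta$. The extra cut splits at most one chain in two. Taking for $\Phi$ the vectors $\pm(\phi_e)_{e\in S}$, extended by either sign at $e_0$ if $e_0\notin S$, gives \eqref{e:cuta}. Taking all sign vectors gives the first half of \eqref{e:cutb}. The second half follows from \eqref{e:LZ}, the first half for the reversed graph, and $\sum_{e\in S}|\zeta_e|\le\sqrt{|S|}\,\|\zeta\|$.
\end{proof}

\section{Eulerian circuits on the torus}\label{sec:torus}

In this section $\M$ and $\rho$ are fixed, $E=\E[\,\cdot\mid\M]$, and constants depend only on $d$. We write $f\lesssim g$ for $f\le K^Cg$. Since $K\ge2$, this absorbs constant factors.

\subsection{Flows}

A nonnegative function on vertices or bonds is \emph{tame} if it is bounded by a function built from the constant $K$ and from $m_b/\rho+\rho h_b1_{\{b\text{ thin}\}}$, by a bounded number of sums, products and convolutions with kernels of bounded $\ell^1$ norm. Bonds are placed at their base points for this purpose. We use only finitely many such constructions. By the H\"older and Young inequalities, we can therefore fix $q_0$ so large that every tame function $W$ below satisfies $\sum W\lesssim V$.

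For example, $L/\rho$ and $h$ are tame, so $N\lesssim\rho V$. Half of the vertices are within distance $K^C$ of a visited one, so $N\gtrsim V$. Either $\rho\le K$, or at least half of the bonds are not thin. In both cases $N\gtrsim\rho V$. This proves the first assertion of Proposition~\ref{prop:diff}.

For a flow $\Theta$ let $\nabla\cdot\Theta(x)=\sum_y\Theta_{xy}$ be its lattice divergence. Its divergence in $\G$ is $\dv\Theta(x)=\sum_ym_{xy}\Theta_{xy}$, whatever the orientation. Let $\pi_*f(x)=\sum_{\pi(y)=x}f(y)$.

\begin{lemma}[Moving a flow to the trace]\label{lem:reroute}
There is a linear map $\Tcal$ on flows, depending only on $\M$ and $\rho$, with $\dv\Tcal\Theta=\pi_*(\nabla\cdot\Theta)$. For each tame $v$ there is a tame $W$ such that
\[
 \sum_bv_bm_b|(\Tcal\Theta)_b|^2\le\rho^{-1}\sum_bW_b|\Theta_b|^2 .
\]
\end{lemma}

\begin{proof}
For a thin bond $b=\{x,y\}$ with base point $x$, choose a self-avoiding path $\Gamma_b$ of the trace from $\pi(x)$ to $\pi(y)$ in $\Lambda_{h_b}(x)$. For other bonds let $\Gamma_b=b$. Send $\Theta_b$ along $\Gamma_b$, sum over $b$, and divide the result on each bond of the trace by its multiplicity. This has the stated divergence.

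The bonds that are not thin contribute at most $2\rho^{-1}\sum v_b|\Theta_b|^2$. If $b'\in\Gamma_b$ then $h_b\ge c\langle b-b'\rangle$, so $\sum_{b:\,b'\in\Gamma_b}h_b^{-d-1}\le C$. By the Cauchy--Schwarz inequality the thin bonds contribute at most
\[
 C\sum_{b\text{ thin}}h_b^{d+1}|\Theta_b|^2\sum_{b'\in\Gamma_b}v_{b'}
 \le C\sum_{b\text{ thin}}h_b^{2d+2}\,\big(v*\langle\cdot\rangle^{-d-1}\big)(b)\,|\Theta_b|^2 .
\]
This has the required form because $\rho h_b1_{\{b\text{ thin}\}}$ is tame.
\end{proof}

Let $\theta^x$ be the gradient flow with $\nabla\cdot\theta^x=1_{\{x\}}-1/V$. The standard gradient bound for the Green function of the torus reads
\begin{equation}\label{e:green}
 |\theta^x_b|\le C\langle x-b\rangle^{1-d}.
\end{equation}
Set $R_x=4\sum_bm_b(\Tcal\theta^x)_b^2$. For visited $x,y$, summation by parts against $\Tcal(\theta^x-\theta^y)$ gives $R(x,y)\le R_x+R_y$. We use these $R_x$ in the norm $\|\cdot\|$. Since $2d-2>d$, Lemma~\ref{lem:reroute} shows that $\rho R$ is tame. A second application gives a tame $W$, fixed from now on, with
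\begin{equation}\label{e:W}
 \|\Tcal\Theta\|^2\le\rho^{-1}\sum_bW_b|\Theta_b|^2 .
\end{equation}
We also have
\begin{equation}\label{e:sumR}
 \sum_eR_e=2\sum_xL_xR_x\lesssim V\lesssim N/\rho .
\end{equation}

Let $\theta^*=\sum_x(L_x/N)\theta^x$. The kernel $r^{-1}\langle\cdot\rangle^{1-d}$ has bounded $\ell^1$ norm, so $r^{d-1}|\theta^*|$ is tame. Hence
\begin{equation}\label{e:star}
 \|\Tcal\theta^*\|^2\lesssim r^{2-d}/\rho\le1/(\rho r).
\end{equation}
For a function $f$ on $\T$ define
\[
 \zeta[f]=\Tcal\sum_xf(x)(\theta^x-\theta^*),\qquad\text{so that}\qquad
 \dv\zeta[f]=\pi_*f-\frac LN\sum_xf(x).
\]

\subsection{Fluctuations of the current}

We will control the current by reversing long excursions, so we first show that there are many vertices at which this can be done. Call a visited vertex \emph{$\kappa$-split} if each of its excursions has length at most $(1-\kappa)N$.

\begin{lemma}[Split vertices]\label{lem:split}
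There is $\kappa=K^{-C}$ such that, if $r\ge1/\kappa$, the expected number of $\kappa$-split vertices given $\G$ is at least $\kappa V$, for every $\G$.
\end{lemma}

\begin{proof}
Let $\ell=\lceil K^{C_1}\rceil$. We will take $\kappa$ small enough that $r>2\ell$. Let $f_x$ be the uniform probability on $\Lambda_\ell(x)$. By \eqref{e:green}, $|\sum_yf_x(y)\theta^y_b|\le C(\ell+\langle x-b\rangle)^{1-d}$. With \eqref{e:W} and \eqref{e:star}, this gives $V^{-1}\sum_x\|\zeta[f_x]\|^2\lesssim1/\ell$.

Let $A_x$ be the event that all visits to $\pi(\Lambda_\ell(x))$ lie in an arc of $\Z/N\Z$ of length at most $N/2$. Cut the circuit at two independent uniform edges. On $A_x$, with probability at least $c$, one chain $\gamma$ avoids this arc and has length at least $N/8$. For that chain, $\D\zeta[f_x](\gamma)=-|\gamma|/N$. Hence $\P(A_x\mid\G)\lesssim\|\zeta[f_x]\|$ by \eqref{e:cutb} and \eqref{e:sumR}. Fix $C_1$ so large that $\P(A_x\mid\G)\le1/2$ for three quarters of all $x$.

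For three quarters of all $x$, the sum of $h$ over $\Lambda_\ell(x)$ is at most $K^C\ell^d$. For these $x$, any two points of $\pi(\Lambda_\ell(x))$ are joined by a path of the trace which has length at most $\ell'=K^{C_2}$ and stays in $\Lambda_{\ell'}(x)$. If a vertex is not $\kappa$-split, its visits are within cyclic distance $\kappa N$ of each other. Neighbours in the trace have visits at consecutive times. So if $\Lambda_{\ell'}(x)$ contains no $\kappa$-split vertex, all visits to $\pi(\Lambda_\ell(x))$ are within $(\ell'+1)(\kappa N+1)$ of each other. This is at most $N/4$ for $\kappa=K^{-C}$ with $C$ large, and then $A_x$ occurs.

Thus for half of all $x$, the box $\Lambda_{\ell'}(x)$ contains a $\kappa$-split vertex with probability at least $1/2$. Summing over $x$ and decreasing $\kappa$ completes the proof.
\end{proof}

For a flow $a$ let $j_a(x)=\frac12\sum_yJ_{xy}a_{xy}$. Then $\sum_xj_a(x)=a(\omega)$, and
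\begin{equation}\label{e:drift}
 \sum_{e^-=x}a_e=\tfrac12\dv a(x)+j_a(x)=\dv\big(\tfrac12a+\zeta[j_a]\big)(x)+\frac{L_x}Na(\omega).
\end{equation}
Equivalently, as functions on the edges of $\G$,
\begin{equation}\label{e:decomp}
 a=a^\to+\D\big(\tfrac12a+\zeta[j_a]\big)+a(\omega)/N .
\end{equation}
All the terms here are determined by $\G$.

\begin{lemma}[The current]\label{lem:current}
There is a tame $v$ such that for every real flow $a$, with $[a]^2=\sum_xv(x)\sum_ym_{xy}a_{xy}^2$,
\[
 E\,a(\omega)^2\lesssim[a]^2,\qquad E\|\zeta[j_a]\|^2\lesssim[a]^2/\rho .
\]
\end{lemma}

\begin{proof}
Put $Q(a)=E\,a(\omega)^2$ and $Q'(a)=\sum_bW_bE\big(\sum_x\theta_b^xj_a(x)\big)^2$. By \eqref{e:W} and \eqref{e:star},
\begin{equation}\label{e:zetaj}
 E\|\zeta[j_a]\|^2\lesssim\rho^{-1}\big(Q'(a)+Q(a)/r\big).
\end{equation}

\emph{Step 1.} We show that for some $A=K^C$,
\begin{equation}\label{e:step1}
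 Q(a)\le A\big(\|a\|^2+Q'(a)\big).
\end{equation}
Lemma~\ref{lem:flip} and the Cauchy--Schwarz inequality give $Q(a)\le CV\|a\|^2$. So we may assume that $r$ exceeds any fixed power of $K$.

Consider the excursions $\gamma$ from a visited vertex $o$. By \eqref{e:decomp}, \eqref{e:LZ}, and \eqref{e:var} applied to $\G$ and to its reverse,
\[
 E\sum_\gamma\Big(a(\gamma)-\frac{|\gamma|}Na(\omega)\Big)^2\le C(1+R_o)\big(\|a\|^2+E\|\zeta[j_a]\|^2\big).
\]
Now reverse these excursions independently with probability $1/2$. The average of the term indexed by $\gamma$ is at least $(1-|\gamma|/N)^2a(\gamma)^2$. The average of $a(\omega)^2$ is $\sum_\gamma a(\gamma)^2$. The event that $o$ is $\kappa$-split is unchanged. Hence the left side is at least $\kappa^2E[a(\omega)^2;\,o\text{ is $\kappa$-split}]$.

Sum over $o$. Since $a(\omega)$ is determined by $\G$, Lemma~\ref{lem:split} gives $Q(a)\lesssim\|a\|^2+E\|\zeta[j_a]\|^2$. Inserting \eqref{e:zetaj} and absorbing the term $Q(a)/r$ proves \eqref{e:step1}.

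\emph{Step 2.} We bound $Q'$ by a small multiple of the best constant for $Q$. Let $C_0$ be a large constant. Say that $x$ is \emph{near} $b$ if $\langle x-b\rangle^{1/2}\le C_0AW_b$, and \emph{far} otherwise. Define
\[
 v(x)=1+R_x+\sum_{b:\,x\text{ near }b}W_b .
\]
The last sum is at most $\sum_bW_b(C_0AW_b)^{2d+2}\langle x-b\rangle^{-d-1}$, so $v$ is tame. Also $\|a\|\le[a]$. Let $A_*<\infty$ be the least constant with $Q(a)\le A_*[a]^2$ for all flows $a$.

By \eqref{e:local}, $Ej_a(x)^2\le\sum_ym_{xy}a_{xy}^2$. Since $\sum_x(\theta^x_b)^2\le C$, the Cauchy--Schwarz inequality gives
\[
 \sum_bW_bE\Big(\sum_{x\text{ near }b}\theta^x_bj_a(x)\Big)^2\le C[a]^2 .
\]
For the far part put $u_b(x)=\theta_b^x1_{\{x\text{ far from }b\}}$. Then $\sum_xu_b(x)j_a(x)=a^b(\omega)$, where $a^b$ is the flow
\[
 a^b_{xy}=\tfrac12\big(u_b(x)+u_b(y)\big)a_{xy}.
\]
This flow does not depend on the orientation, so $Q(a^b)\le A_*[a^b]^2$. For every $x$, since $d\ge3$,
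\[
 \sum_bW_bu_b(x)^2\le\frac C{C_0A}\sum_b\langle x-b\rangle^{5/2-2d}\le\frac C{C_0A}.
\]
Therefore $\sum_bW_b[a^b]^2\le C[a]^2/(C_0A)$, and
\[
 Q'(a)\le C\Big(1+\frac{A_*}{C_0A}\Big)[a]^2 .
\]
With \eqref{e:step1} this gives $A_*\le CA+CA_*/C_0$. For $C_0$ large we conclude that $A_*\le CA$ and $Q'(a)\le C[a]^2$. The second assertion now follows from \eqref{e:zetaj}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:diff}}

We apply Lemma~\ref{lem:current} to each coordinate of $X$. As $[X]^2\lesssim N$,
\begin{equation}\label{e:X}
 E|X(\omega)|^2\lesssim N,\qquad E\|\zeta[j_X]\|^2\lesssim N/\rho .
\end{equation}
The first bound is the assertion about $\hat\omega(n)$.

For $\lambda\in[1/N,1]$, let $S$ contain each edge with probability $\lambda$, independently of the other edges and of the circuit. By \eqref{e:sumR},
\begin{equation}\label{e:H}
 EH\le1+\log(1+\lambda N)+K^C\lambda N/\rho,\qquad E(H+|S|)\lesssim\lambda N .
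\end{equation}
We apply Lemma~\ref{lem:cut} given $\G$ and $S$, and then average using the Cauchy--Schwarz inequality.

\subsubsection{Upper bound}

We may assume $t\le N$. Let $D_j$ be the mean length of the sum of $X$ over the $j$ edges following a uniform time. Then $E\Dcal_t\le D_t$, and $D_j$ is subadditive. By \eqref{e:decomp}, \eqref{e:cutb} and \eqref{e:X},
\[
 \lambda^2N\sum_{j=1}^N(1-\lambda)^{j-1}D_j\le E\sum_{e\in S}|X(\gamma_e)|\lesssim N\sqrt\lambda .
\]
With $\lambda=1/t$ this gives $t^{-1}\sum_{j\le t}D_j\lesssim\sqrt t$. Averaging $D_t\le D_j+D_{t-j}$ over $j$ yields
\begin{equation}\label{e:upper}
 D_t\lesssim\sqrt t .
\end{equation}

\subsubsection{Lower bound}

Let $\rho=1$. Let $\psi(x)=e^{ip\cdot x}$ with $p\in\frac{2\pi}r\Z^d$ and $0<|p|\le1$. We show that $\psi$ averages out along a chain, which forces the chain to move.

A multiple $\Theta$ of the gradient of $\psi$ satisfies $\nabla\cdot\Theta=\psi$ and $|\Theta|\le C/|p|$. So $\zeta=\Tcal\Theta$ has $\|\zeta\|^2\lesssim V/|p|^2$. Put $g_e=|\pi^{-1}(e^-)|/L_{e^-}$. The function $|\pi^{-1}(\cdot)|\le C\,h^{d+1}*\langle\cdot\rangle^{-d-1}$ is tame, and so
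\[
 \sum_eg_e=V,\qquad\sum_eg_e^2\lesssim V,\qquad\sum_e|(\D\zeta)_e-g_e\psi(e^-)|\le\sum_y|\psi(y)-\psi(\pi(y))|\lesssim|p|V .
\]
With probability at least $1/2$ the set $S$ is nonempty. In that case
\[
 V\le\sum_{e\in S}|\D\zeta(\gamma_e)|+K^C|p|V+\sum_{e\in S}\sum_{f\in\gamma_e}g_f|\psi(f^-)-\psi(e^+)|.
\]
Let $d_j=E|\psi(Y_j)-1|$. Take expectations, use \eqref{e:cutb} for the first term, and use the Cauchy--Schwarz inequality for the last. This gives
\[
 1\lesssim\frac{\sqrt\lambda}{|p|}+|p|+\Big(\sum_{j\ge0}\lambda(1-\lambda)^jd_j\Big)^{1/2}.
\]
By subadditivity $d_j\le(j/t)d_t+\max_{i<t}d_i$. Also $d_i\le|p|D_i+2i/N$, where the last term accounts for the closing edge. With \eqref{e:upper} we obtain
\[
 1\lesssim\frac\lambda{|p|^2}+|p|\sqrt t+\frac tN+\frac{d_t}{\lambda t}.
\]
Let $\eps=K^{-C}$ with $C$ large, and suppose $t\le\eps^6r^2$. Then $t/N\le\eps^5$. We may choose $\lambda=\eps^3/t$, and $p$ with $|p|\sqrt t\in[\eps,2\eps]$. The last display then gives $d_t\ge\eps^4$. Finally $d_t\le|p|E\Dcal_t+2t/N$, also when $\Dcal_t$ is defined with the torus distance. This proves the lower bound.\qed

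\subsection{Proof of Proposition \ref{prop:BM}}

Now $K$ is bounded, so $\lesssim$ hides only a constant. Let $t\to\infty$ with $t\le r^2$, and note that $N/t\to\infty$. Let $p\in\frac{2\pi}r\Z^d$ satisfy $\sqrt t\,p\to q\in\R^d$. Put $\psi(x)=e^{ip\cdot x}$ and $\varphi_j=E\psi(Y_j)$. Time reversal shows that $\varphi_j$ is real.

\subsubsection{One increment}

We prove that for every $s\ge0$,
\begin{equation}\label{e:one}
 \varphi_j\to e^{-s|q|^2/(2d)}\qquad\text{if }j/t\to s .
\end{equation}
Let $\bar m=N/(dV)$ and $\Theta_{xy}=(m_{xy}-\bar m)X_{xy}$. Then $\dv\Tcal\Theta=\nabla\cdot\Theta=\dv X$. By \eqref{e:W},
\[
 \|\Tcal\Theta\|^2\le\rho^{-1}(\eta N)^{1/2}\Big(\sum_bW_b^2|m_b-\bar m|^3\Big)^{1/2}\lesssim\sqrt\eta\,N .
\]
So $\zeta=\frac12\Tcal\Theta+\zeta[j_X]$ satisfies, by \eqref{e:drift} and \eqref{e:X},
\begin{equation}\label{e:smalldrift}
 \sum_{e^-=x}X_e=\dv\zeta(x)+\frac{L_x}NX(\omega),\qquad E\|\zeta\|^2=o(N).
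\end{equation}
From $\eta\to0$ and $EJ_b^2\le2m_b$ we also have
\begin{equation}\label{e:iso}
 \sum_x\sum_{y\sim x}E|k_{xy}-L_x/(2d)|=o(N).
\end{equation}

Let $\chi$ be the flow $\chi_{xy}=\psi(y)-\psi(x)$, and let $\zeta'_e=i\psi(e^-)\,p\cdot\zeta_e$. We have
\[
 \chi_e=\psi(e^-)\big(ip\cdot X_e-\tfrac12(p\cdot X_e)^2+O(|p|^3)\big),\qquad
 |\dv\zeta'(x)-i\psi(x)\,p\cdot\dv\zeta(x)|\le|p|^2\sum_{e^+=x}|\zeta_e| .
\]
Average the first formula over the edges leaving each vertex. By \eqref{e:X}, \eqref{e:smalldrift} and \eqref{e:iso},
\[
 \chi_e+\frac{|p|^2}{2d}\psi(e^-)=\chi^\to_e+(\D\zeta')_e+\mathrm{err}_e,\qquad E\sum_e|\mathrm{err}_e|=o(N/t).
\]

Take $\lambda=\alpha/t$ with $\alpha>0$ fixed. Sum this identity along $\gamma_e$, multiply by $\overline{\psi(e^+)}$, sum over $e\in S$, and take expectations. We have $\|\chi\|^2=O(N/t)$, and $EH=o(N/t)$ by \eqref{e:H}. So $\chi^\to$ contributes $o(N/t)$ by \eqref{e:cuta}. As $E\|\zeta'\|^2=o(N/t)$, the term $\D\zeta'$ contributes $o(N/t)$ by \eqref{e:cutb}.

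On the left side $\chi$ telescopes, except in the chain containing the closing edge. The length of the chain after a cut is geometric with parameter $\lambda$, truncated at $N$. With $\Phi=\sum_{j\ge0}\lambda(1-\lambda)^j\varphi_j$, the left side is thus
\[
 \lambda N\Big(\Phi-1+\frac{|p|^2}{2d\lambda}\Phi+o(1)\Big).
\]
Hence $\Phi\to\alpha/(\alpha+|q|^2/(2d))$ for every $\alpha>0$. By \eqref{e:upper}, $|\varphi_j-\varphi_i|\le C\sqrt{|j-i|/t}+2|j-i|/N$. Compactness and uniqueness of Laplace transforms now give \eqref{e:one}.

\subsubsection{Finite-dimensional distributions}

Fix $a>0$ and let $Y^\pm=(Y_{\pm j})_{0\le j\le at}$. For functions $f,g$ of such paths, define
\[
 \mathcal B(f,g)=E\big[f(Y^+)\overline{g(Y^-)}\big].
\]
This form is Hermitian by time reversal. We claim that it is asymptotically nonnegative:
\begin{equation}\label{e:RP}
 \mathcal B(f,f)\ge-o(1)\,\|f\|_\infty^2\qquad\text{uniformly in }f .
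\end{equation}

Read the excursions from $x=\omega(U)$ in order, starting at time $U$. Call an excursion \emph{long} if its length is at least $at$, and let $Z$ be the number of long ones. Cutting after each long excursion gives $Z$ blocks and a remainder. Given $Z\ge2$, the blocks are exchangeable, and $Y^+$ is the beginning of the first block. Reversing everything after the first block preserves the law, and turns $Y^-$ into the beginning of the second block. Exchangeable variables $f_1,\dots,f_Z$ satisfy $Ef_1\bar f_2\ge-\|f\|_\infty^2/(Z-1)$, because $E|\sum f_i|^2\ge0$. So \eqref{e:RP} follows if $Z\to\infty$ in probability.

Let $y$ be an independent uniform vertex. There are $O(V/\rho)$ thin bonds, so $y$ is visited and different from $x$ with probability tending to one. By tameness, $\rho R_x$, $\rho R_y$ and $L_x/\rho$ are tight. Lemma~\ref{lem:cross} then shows that $\rho/Z_{xy}$ is tight. On the other hand, given the circuit and $U$, the expected number of short excursions that visit $y$ is at most $L_xat/V$. This is $o(\rho)$ in probability, since $t\le r^2\ll V$. Hence $Z\to\infty$, which proves \eqref{e:RP}.

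Take $f(Y^+)=\psi(Y_j)-\varphi_j$ with $j/t\to s<a$. By \eqref{e:one}, $\mathcal B(f,f)=\varphi_{2j}-\varphi_j^2\to0$. Applying \eqref{e:RP} to $g+wf$ for arbitrary fixed $w\in\mathbb C$ shows that $\mathcal B(f,g)\to0$ for every uniformly bounded sequence $g$. By stationarity and induction, the joint characteristic function of successive increments therefore factorises in the limit, with factors given by \eqref{e:one}.

For $t=r^2$ this is the convergence of all Fourier coefficients on the continuum torus. For $t\ll r^2$, every $q\in\R^d$ is a limit of admissible $\sqrt t\,p$, and $t^{-1/2}Y_{\lfloor st\rfloor}$ is tight by \eqref{e:upper}. This proves both assertions.\qed

\section{The trace of a supercritical walk}\label{sec:trace}

Fix $\beta_0\in(0,1)$ and $z>z_c(\beta_0)$, and let $\beta\le\beta_0$. Constants in this section may depend on $d,\beta_0,z$, but not on $\beta$.

\subsection{Local times}

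By \eqref{e:BEST}, the total weight of the walks with given endpoints and given $(k_{xy})$ is
\[
 \tau(\G)\prod_{x\text{ visited}}(L_x-1)!\,(1-\beta)^{\binom{L_x}2}\prod_{(x,y):\,x\sim y}\frac{z^{k_{xy}}}{k_{xy}!}.
\]
The number $\tau(\G)$ is affine in each $k_{xy}$, with nonnegative coefficients. So if $x$ is visited, adding one to both $k_{xy}$ and $k_{yx}$ multiplies this weight by
\begin{equation}\label{e:ratio}
 \vartheta\,\frac{z^2L_x(L_y\vee1)(1-\beta)^{L_x+L_y}}{(k_{xy}+1)(k_{yx}+1)},\qquad
 1\le\vartheta\le\Big(1+\frac1{k_{xy}}\Big)\Big(1+\frac1{k_{yx}}\Big).
\end{equation}

\begin{lemma}[Upper tails]\label{lem:tail}
There is $C_1$ such that $\P(\beta m_b\ge u\mid m_{b'},\,b'\ne b)\le Ce^{-cu^2/\beta}$ for $u\ge C_1$. Consequently, for every set $A\subset\T$,
\begin{equation}\label{e:tail}
 \E\exp\Big(c\sum_{x\in A}(\beta L_x)^2\Big)\le C^{|A|}.
\end{equation}
\end{lemma}

\begin{proof}
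Condition also on the unordered pair of endpoints, and let $P(m)$ be the conditional probability that $m_b=m$, where $b=\{x,y\}$. Let $m\ge32$. By Lemma~\ref{lem:flip}, at least half of $P(m)$ comes from walks with $|J_b|\le m/2$, that is, with $k_{xy},k_{yx}\ge m/4$. Subtract one from both numbers and apply \eqref{e:ratio}, in which $L_x,L_y\ge m/4$. Since $Le^{-\beta L}\le C\beta^{-1}e^{-\beta L/2}$, we get
\[
 P(m)\le C(\beta m)^{-2}e^{-\beta m/4}P(m-2).
\]
If $\beta m\ge C_1$, iterating down to about $m/2$ gives $P(m)\le e^{-c\beta m^2}$. This proves the first assertion. The second follows by successive conditioning, because $L_x\le1+\frac12\sum_ym_{xy}$.
\end{proof}

\subsection{Holes}

\begin{lemma}[Holes are small]\label{lem:hole}
For all $x$ and $s$, $\P(\operatorname{dist}(x,\pi(x))\ge s)\le Ce^{-cs^2}$.
\end{lemma}

\begin{proof}
We first construct a family of walks from $0$ in $[-s,s]^d\subset\Z^d$ which all have the same length, satisfy $\sum_xL_x^2\le Cs^2$, and have total weight at least $ce^{cs^2}$. By monotonicity we may take $\beta=\beta_0$.

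Concatenate $k$ independent blocks. Each block is an $\ell$-step WSAW on $\Z^d$ followed by $\ell'=\lceil\ell^{3/4}\rceil$ steps of simple random walk. Let $I$ be the number of intersecting pairs of times, and let $I_0$ count those within a single WSAW piece. Let $L'$ be the local time of the WSAW pieces, and $L''=L-L'$. Penalising intersections lowers their mean, so $EI_0\le Ck\ell$.

Two positions separated by $j$ simple random walk steps coincide with probability at most $Cj^{-d/2}$. So the mean number of intersections between different WSAW pieces is at most $Ck\ell^2(\ell')^{-d/2}\le Ck\ell^{7/8}$. Likewise $E\|L''\|_2^2\le Ck\ell'$. It follows that $E\|L'\|_2^2\le Ck\ell$, and by the Cauchy--Schwarz inequality $E(L',L'')\le Ck\ell^{7/8}$. Hence $E(I-I_0)\le Ck\ell^{7/8}$.

The block displacements are symmetric and bounded. By the inequalities of Markov and Kolmogorov, with probability at least $1/4$ we have $I-I_0\le Ck\ell^{7/8}$ and $\|L\|_2^2\le Ck\ell$, and the walk stays within distance $C\ell\sqrt k$ of $0$. These walks have total weight at least
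\[
 \tfrac14\big(z^\ell c_\ell\,(2dz)^{\ell'}e^{-C\ell^{7/8}}\big)^k\ge\tfrac14\big((z/z_c)^\ell e^{-C\ell^{7/8}}\big)^k .
\]
Fix $\ell$ large and take $k=\lfloor cs^2\rfloor$. This gives the family.

Now suppose that $\pi(x)=y$ is at graph distance $s$ from $x$, and that $\beta L_y\le s$. The box $\Lambda_{s/(2d)}(x)$ is unvisited and does not wrap around the torus. At the first visit to $y$, insert a geodesic to $x$, a walk of the family for this box, a geodesic back to $x$, and a geodesic to $y$. By the Cauchy--Schwarz inequality the geodesics create $O(s^{3/2})$ intersections away from $y$. They therefore cost a factor of at least $e^{-Cs^{3/2}}$ in total. For fixed $y$, the original walk and the inserted walk can be recovered from the result. So the event considered has probability at most $Ce^{-cs^2}$. By \eqref{e:tail} the same bound holds for $\P(\beta L_y>s)$. Summing over $y$ proves the lemma.
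\end{proof}

\subsection{Local connectivity}

\begin{lemma}[The trace is locally connected]\label{lem:conn}
For every $q$ there is $C_q$ such that $\P(h_b>R)\le C_qR^{-q}$ for all $b$ and all $R\ge1$.
\end{lemma}

\begin{proof}
Take the base point of $b$ as origin. Since $h_b\le r$, it suffices to bound $\P(h_b>4R)$ for large $R\le r/10$. By Lemma~\ref{lem:hole} it is enough to show that, with probability $1-O(R^{-q})$, all visited vertices of $\Lambda_R$ are connected by the trace inside $\Lambda_{4R}$.

Let $s=\lceil(\log R)^{3/5}\rceil$ and $\ell=\lfloor R/s\rfloor$. For $u\in\Z^d$ with $|u|_\infty\le3\ell$, the \emph{cell} $u$ is the set of bonds with base point in $su+[0,s)^d$. Each cell is connected, with diameter at most $2ds$. Cells whose indices are nearest neighbours share a vertex. Cells with $|u-u'|_\infty\ge2$ share none.

Let $G_1$ be the event that every cell contains a step. Let $G_2$ be the event that $\beta\sum_{x\in\Gamma}L_x\le(\log R)^{9/10}$ for every path $\Gamma$ in $\Lambda_{4R}$ with at most $2ds$ bonds. By Lemma~\ref{lem:hole}, \eqref{e:tail} and the Cauchy--Schwarz inequality,
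\[
 \P\big((G_1\cap G_2)^c\big)\le R^dC^se^{-c(\log R)^{6/5}}=O(R^{-q}).
\]

A \emph{run} is a maximal sequence of consecutive steps in one cell. Let $I=\lceil(\log R)^2\rceil$ and $\ell_i=3\ell-i\lfloor\ell/I\rfloor$ for $0\le i\le I$. Let $\mathsf H_i$ be the multigraph of all the steps in the cells, with one change: in each cell with $|u|_\infty\le\ell_i$, the first run is replaced by a single edge joining its endpoints. We assign that edge to the cell. Vertices connected in $\mathsf H_i$ are connected in $\mathsf H_{i+1}$, and also in the trace inside $\Lambda_{4R}$. Let $n_i$ be the number of components of $\mathsf H_i$ with an edge in a cell $|u|_\infty\le\ell_i$. We claim that
\begin{equation}\label{e:halve}
 \P\big(G_1\cap G_2\cap\{n_{i+1}>\max(1,n_i/2)\}\big)\le CR^de^{-\sqrt R}.
\end{equation}
Since $n_0\le CR^d$, this gives $n_I=1$ with the required probability. As $\ell_I\ge2\ell$, the lemma follows.

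To prove \eqref{e:halve}, erase the first runs in the cells of the layer $\ell_{i+1}<|u|_\infty\le\ell_i$, keeping their endpoints and cells, and condition on what remains of the walk. This determines $\mathsf H_i$ and $G_1$. Each erased run can be any nonempty walk in its cell with the prescribed endpoints.

Assume $G_1$, and suppose that at least two components of $\mathsf H_i$ have edges in cells $|u|_\infty\le\ell_{i+1}$; otherwise $n_{i+1}\le1$. Let $\Ccal$ be one of them. Following the walk outwards shows that each of these components has an edge in every shell $\{|u|_\infty=j\}$ of the layer. A shell is connected, so in each shell one of two cases occurs.
\begin{itemize}
\item Some cell has an edge in $\Ccal$ and an edge outside $\Ccal$. Select this cell and an endpoint $y$ of one of its edges, chosen so that exactly one of $y$ and the first run belongs to $\Ccal$.
\item Two neighbouring cells have their first runs in $\Ccal$ and outside $\Ccal$ respectively. Select both cells and a common vertex $y$.
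\end{itemize}
Say that the shell \emph{succeeds} if the first runs of its selected cells visit $y$. In that case $\Ccal$ is joined in $\mathsf H_{i+1}$ to another of the $n_i$ components.

Use every second shell, which gives $w\ge R/(\log R)^3$ shells with disjoint vertex sets. Take a walk in $G_2$ for which all of them fail. For any subset of these shells, insert at the start of each selected run a fixed shortest path in its cell to $y$ and back. This respects the conditioning. It multiplies the weight by at least $\eps=\exp(-C(\log R)^{9/10})$ for each shell in the subset. The subset can be recovered as the set of successful shells, and then so can the original walk.

Hence the conditional probability that $G_2$ holds and all $w$ shells fail is at most $(1+\eps)^{-w}\le e^{-\sqrt R}$. If some shell succeeds for every $\Ccal$, then each component counted by $n_{i+1}$ contains at least two of those counted by $n_i$. A union bound over $\Ccal$ proves \eqref{e:halve}.
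\end{proof}

\subsection{Proof of Proposition \ref{prop:trace}}

Part (i) follows from Lemmas~\ref{lem:tail} and~\ref{lem:conn} with $\beta_0=\beta$, and Jensen's inequality.

For (ii), fix $\beta_0$ with $z_c(\beta_0)<z$, and let $\beta$ be small and $r$ large. Call an event \emph{rare} if its probability is at most $Ce^{-c/\beta}$. By Lemma~\ref{lem:tail}, the event $\{\beta L_x>C_2\}$ is rare for a suitable $C_2$. We show that $\{\beta m_b<\delta\}$ is rare for some $\delta>0$.

Choose $\ell$ and $\eps>0$ so that the top eigenvalue of the adjacency matrix of $\Lambda_\ell$ is at least $e^{4\eps}/z$. This is possible because $2dz>1$. For even $j$, there are then at least $c(e^{4\eps}/z)^j$ closed $j$-step walks in the box from each of its vertices. Suppose that $\Lambda_\ell(x)$ is visited and that $\beta L\le\eps$ throughout it. Insert such a closed walk at the first visit to the box, with a fixed even $j\in[\eps/(2\beta),\eps/\beta]$. This operation is injective, and the new intersections cost a factor of at least $(1-\beta)^{2\eps j/\beta}\ge e^{-3\eps j}$. So this situation has probability at most $Ce^{-\eps j}$, and is rare.

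Next, for every $\alpha>0$ there is $\alpha'>0$ such that $\{\beta L_x\ge\alpha,\ \beta m_{xy}<\alpha'\}$ is rare for neighbours $x,y$. Indeed, we may assume $\beta L_x,\beta L_y\le C_2$. Increase $k_{xy}$ and $k_{yx}$ by one, $\lfloor\alpha'/\beta\rfloor$ times. At each stage $L_y\vee1\ge(k_{xy}+1)/2$ and $k_{yx}+1\le3\alpha'/\beta$. So the factor \eqref{e:ratio} is at least $c\alpha/\alpha'$, which exceeds $2$ for small $\alpha'$.

Since $L_y\ge m_{xy}/2$, we can iterate this a bounded number of times across $\Lambda_\ell(x)$. We obtain $\delta>0$ such that the following event is rare: $x$ is visited and some bond at $x$ has $\beta m_b<\delta$. If $x$ is not visited, then $\pi(x)$ has an unused bond. This is rare too, by a union bound up to distance $1/\beta$ and by Lemma~\ref{lem:hole} beyond that distance. Thus for $\rho=\delta/\beta$ it is rare for a given bond to be thin. Lemmas~\ref{lem:tail} and~\ref{lem:conn} and the Cauchy--Schwarz inequality now give $\E K_\rho\le C$.

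It remains to show that $\eta\to0$. By Proposition~\ref{prop:diff}, $N/V\to\infty$ in probability. Given $N$, the law of $\omega$ is that of a stationary simple random walk tilted by $(1-\beta)^{F/2}$, where $F=\sum_x(L_x-N/V)^2$. Let $\mu_p$ be the eigenvalues of the transition matrix. The mean of $F$ for the simple random walk is
\[
 \frac1V\sum_{p\ne0}\sum_{s,t=0}^n\mu_p^{|t-s|}\le\frac{CN}V\sum_{p\ne0}\frac1{1-\mu_p}\le CN .
\]
The tilt lowers this mean, so $N^{-1}\sum_x|L_x-N/V|\to0$ in probability. By Jensen's inequality, the density of the tilted law is at most $e^{C\beta N}$.

For the simple random walk, any signed sum of the quantities $k_{xy}-L_x/(2d)$ differs by at most $1$ from a martingale with bounded increments. Apply Azuma's inequality and a union bound over the signs. For fixed $\eps'>0$ this gives
\[
 \P\Big(\sum_x\sum_{y\sim x}|k_{xy}-L_x/(2d)|>\eps'N\;\Big|\;N\Big)\le2^{2dV}e^{C\beta N-c\eps'^2N},
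\]
which tends to zero. Together with the estimate on $L$, this proves that $\eta\to0$ in probability.\qed

\end{document}
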